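\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newenvironment{demo}[1]{\par\medskip\noindent{\em #1.}\enspace}{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Hilbert schemes of an arbitrary surface\\ and hyperoctahedral convolution}
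\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the rational cohomology ring of the Hilbert scheme of $n$ points on any smooth projective complex surface is a convolution algebra for the pair $(S_{2n},\Z_2\wr S_n)$. Its coefficients lie in an unoriented topological field theory whose crosscap is the canonical class, and Lehn's boundary operator is the convolution with the double coset of a transposition. The same holds for Chow motives.
\end{abstract}

\section*{Introduction}

Two families of commutative rings are known to assemble into Fock spaces. One consists of the centers of the group algebras of the symmetric groups $S_n$, or of the wreath products $\Gamma\wr S_n$. The other consists of the cohomology rings of the Hilbert schemes $\Xn$ of points on a smooth projective surface $X$ \cite{N,Gr}. Lehn \cite{L} expressed the cup product with the boundary of $\Xn$ as a cubic operator in the Heisenberg generators, and derived the Virasoro algebra from it. Frenkel and Wang \cite{FW} obtained a similar operator from the convolution with a class of transpositions in $\Gamma\wr S_n$ (see \cite{Go} for trivial $\Gamma$). They asked how exactly the two constructions are related.

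The answer is known when the canonical class $K$ vanishes. Lehn and Sorger \cite{LS1} and Vasserot \cite{V} described the cup product for the affine plane by the convolution of $S_n$. Lehn and Sorger \cite{LS2} then treated projective surfaces with numerically trivial $K$, using permutations whose cycles are labelled by classes on $X$. Motivic versions for abelian and K3 surfaces are the subject of \cite{FTV,FT}.

For other surfaces there is an evident obstacle. A transposition always changes the number of cycles of a permutation, while Lehn's operator has a term, proportional to $K$, which preserves the cycle type. The ring $H^*(\Xn)$ is still determined by commutation relations of operators \cite{L,LQW1}. Costello and Grojnowski \cite{CG} described it by Dunkl operators, and Li and Shi \cite{LSh} recently found the full Heisenberg expansions of the Chern character operators. Li and Qin \cite{LQ} proved that the ring built from $S_n$ reappears once the cup product is corrected by Gromov--Witten invariants. None of these works identifies the cup product itself with a convolution.

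In this paper we do so for every $X$. We replace permutations of $n$ points by pairs of perfect matchings of $2n$ points, that is, the class algebra of $S_n$ by the Hecke algebra of the wreath product $\Z_2\wr S_n\subset S_{2n}$. Two matchings $m,m'$ form a union of circles $C(m,m')$. A transposition can join two circles or cut one, and it can also twist one. The twist will account for $K$. We attach to $X$ an unoriented two-dimensional topological field theory $Z$ in which the M\"obius band has value $K$, and we prove that there is an isomorphism of rings
\[
 H^*(\Xn,\Q)\ \cong\ \Big(\bigoplus_{m,m'}Z\big(C(m,m')\big)\Big)^{S_{2n}},
\]
with a convolution product on the right. Under this isomorphism Lehn's operator and the operator of Frenkel and Wang become two instances of one convolution operator. The Jucys--Murphy elements of $S_{2n}$ become the Chern roots of the tautological bundle $(\cO_X\oplus\omega_X)^{[n]}$. The isomorphism holds for Chow motives, and so it describes the Chow ring of $\Xn$ as well.

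As a consequence, every intersection number of Heisenberg monomials on $\Xn$ is a weighted count of surfaces glued from $2n$ polygons. Only spheres, projective planes, tori and Klein bottles contribute, with the respective weights $1$, $K$, $-(K^2+c_2)$ and $K^2$.

Several ingredients come from earlier work. The torus-equivariant cohomology of the Hilbert schemes of the plane is governed by Jack polynomials (see \cite{LQW2,Mo}). At the Jack parameter $2$ these are spherical functions for $(S_{2n},\Z_2\wr S_n)$ and enumerate maps on unoriented surfaces \cite{M,HSS,GJ}. The interpretation of the extra term of the Jack Laplacian as a twist is familiar in that theory (see \cite{CD}). Our algebra is modelled on Khovanov's arc ring \cite{Kh}, with all matchings in place of the planar ones. The comparison through Jucys--Murphy elements follows the strategy of \cite{LS2,QW}, and the behavior of these elements on $\Z_2\wr S_n$-invariant vectors was studied in \cite{ZJ,Ma}. The new point is that every projective surface fits the Jack parameter $2$, once its cohomology is enlarged by a summand on which the reversal of a circle acts by $-1$.

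There are three sections. Sect.~\ref{s_hilb} collects the facts on Hilbert schemes that we use. In Sect.~\ref{s_conv} we construct the field theory and its convolution algebras. The main results are stated and proved in Sect.~\ref{s_main}.

\section{Basics of Hilbert schemes and the Heisenberg algebra}\label{s_hilb}

We treat cohomology and motives together. Let $\cC$ be a $\Q$-linear additive symmetric monoidal category in which idempotents split. We write formulas in terms of elements. Each such formula is multilinear and stands for an equality of morphisms out of a tensor product. The symmetry of $\cC$ is understood wherever the order of the letters changes, in particular in commutators.

Two cases matter, and in each a smooth projective variety $M$ defines a commutative Frobenius algebra $H(M)$ in $\cC$.
\begin{itemize}
\item $\cC$ is the category of super vector spaces and $H(M)=H^*(M,\Q)$. Our convention is then the usual sign rule.
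\item $\cC$ is the category of $\Z/2$-graded rational Chow motives over $\mathbb C$, with the sign rule, and with correspondences of all codimensions as morphisms. Here $H(M)$ is the motive of $M$, placed in even degree. The morphisms from the unit object to $H(M)$ form the rational Chow ring of $M$.
\end{itemize}
The results on cohomology do not depend on anything said about the second case.

Let $X$ be a smooth projective complex surface, with canonical class $K$, second Chern class $c_2$ and diagonal $\delta:X\to X\times X$. For $k\ge1$ and $a\in H(X)$ let $q_k(a):H(\Xn)\to H(X^{[n+k]})$ be Nakajima's creation operator. We write $q_iq_j(a\otimes b)=q_i(a)q_j(b)$. Let $\cZ_n\subset\Xn\times X$ be the universal subscheme, and let $\Ch$ denote the Chern character. For $k\geq 0$ put
\[
 \fg_k(a)=k!\,\mathrm{pr}_{1*}\Big(\big(\Ch(\cO_{\cZ_n})\td(X)\big)_{k+2}\cdot\mathrm{pr}_2^*a\Big)\in H(\Xn),
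\]
where the subscript is the complex codimension. By the Riemann--Roch theorem, the tautological bundle of a vector bundle $E$ on $X$ has
\begin{equation}\label{e_grr}
 \Ch(E^{[n]})=\sum_{k\ge0}\frac1{k!}\,\fg_k(\Ch E).
\end{equation}
We use the same symbol for a class and for the operator of multiplication by it. Lehn's boundary operator is $\fd=\fg_1(1)=c_1(\cO_X^{[n]})$.

\begin{theorem}\label{t_known}
{\rm (i)} The operators $q_k(a)$ commute. Applied to $1\in H(X^{[0]})$, they identify $\bigoplus_nH(\Xn)$ with the symmetric algebra on one copy of $H(X)$ for each $k\ge1$. The unit of $H(\Xn)$ is $q_1(1)^n/n!$. The integral of $q_1(a_1)\cdots q_1(a_n)$ is $\prod_i\int_Xa_i$, and every other monomial has integral zero.

{\rm (ii)} The operator $\fd$ acts on a monomial as the sum of the substitutions
\begin{align*}
 q_k(a)q_l(b)&\longmapsto-kl\,q_{k+l}(ab),\\
 q_k(a)&\longmapsto\frac k2\sum_{i+j=k}q_iq_j(\delta_*a)+\binom k2q_k(Ka),
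\end{align*}
taken over its unordered pairs of factors and over its factors respectively. Here $i,j\ge1$.

{\rm (iii)} We have $[\fg_k(a),q_1(b)]=(\ad\fd)^k\,q_1(ab)$.
\end{theorem}

All of this is known. In cohomology, (i) is due to Nakajima and Grojnowski \cite{N,Gr}, and (ii) and (iii) to Lehn \cite{L} (see also \cite{LQW1}).

For motives, the monomial $q_{\la_1}\cdots q_{\la_\ell}$ is the closure in $\Xn\times X^\ell$ of the locus of subschemes having lengths $\la_1,\dots,\la_\ell$ at $\ell$ distinct points. Thus (i) is the theorem of de~Cataldo and Migliorini \cite{dCM}. Part (ii) is Theorem~1.6 of Maulik and Negu\c t \cite{MN}, in whose notation $\fd=\mathfrak G_3(1)-\frac12\mathfrak G_2(K)$. They write it in the language of operators, and we use it, as in \cite{NOY}, as an identity of correspondences.

Lehn's proof of (iii) works for cycles, as we recall. The operator $q_1$ is given by the incidence variety $X^{[n,n+1]}$ with its map $\rho$ to $X$. On $X^{[n,n+1]}\times X$ the kernel of $\cO_{\cZ_{n+1}}\to\cO_{\cZ_n}$ is a line bundle $\mathcal L$ on the graph of $\rho$. By Riemann--Roch, the two pullbacks of $\fg_k(a)$ to $X^{[n,n+1]}$ differ by $c_1(\mathcal L)^k\rho^*a$. Hence both sides of (iii) are given by the class $c_1(\mathcal L)^k\rho^*(ab)$.

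\begin{lemma}\label{l_unique}
Let $R(a)$, $a\in H(X)$, be a family of operators on $\bigoplus_nH(\Xn)$ which commute with $\fd$ and with $q_1(b)$, and which vanish on $H(X^{[0]})$. Then $R=0$.
\end{lemma}

\begin{demo}{Proof}
Theorem~\ref{t_known}(ii) gives $[[\fd,q_1(1)],q_k(b)]=-k\,q_{k+1}(b)$. By induction $R(a)$ commutes with every $q_k(b)$, and we apply Theorem~\ref{t_known}(i).
\end{demo}

\section{Convolution algebras of the hyperoctahedral pair}\label{s_conv}

An {\em unoriented field theory} is a symmetric monoidal functor $Z$ to $\cC$ from the category of closed $1$-manifolds and their cobordisms, with no orientations. By Turaev and Turner \cite{TT}, such a theory is the same as a commutative Frobenius algebra $B$, with product $\mu$, counit $\ep$ and coproduct $\Delta_B$, together with an involution $\phi$ of the Frobenius algebra $B$ and an element $\theta\in B$, such that
\begin{equation}\label{e_tt}
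 \phi(\theta b)=\theta b\quad(b\in B),\qquad \mu(\phi\otimes1)\Delta_B(1)=\theta^2 .
\end{equation}
This amounts to a presentation of the cobordism category, so it holds for any $\cC$ (see also \cite{Cz}).

An orientation of a circle $C$ identifies $Z(C)$ with $B$, and reversing it acts by $\phi$. The element $\theta$ is the value of the M\"obius band. A connected cobordism $\Sigma$, with suitably oriented boundary, acts by multiplying its inputs together with an element $w(\Sigma)$, and then applying the iterated coproduct, or $\ep$ if there are no outputs. With $h=\mu\Delta_B(1)$ we have
\begin{equation}\label{e_w}
 w(\Sigma)=\begin{cases}h^g&\text{if $\Sigma$ is orientable of genus $g$,}\\
 \theta^g&\text{if $\Sigma$ is nonorientable with $g$ crosscaps.}\end{cases}
\end{equation}

Let $A=B^\phi$ and $\pi=\frac12(1+\phi)$. Then $A$ is a Frobenius algebra with counit $\ep$ and coproduct $\Delta=(\pi\otimes\pi)\Delta_B$, and it contains $\theta$. For any circle $C$ it is a direct summand of $Z(C)$, independently of orientation. The two eigenspaces of $\phi$ are orthogonal, so (\ref{e_tt}) gives
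\begin{equation}\label{e_h}
 h+\theta^2=2\mu\Delta(1).
\end{equation}

\begin{proposition}\label{p_tft}
For every $X$ there is an unoriented field theory with
\begin{equation}\label{e_X}
 A=H(X),\qquad \ep|_A=-2\int_X,\qquad \theta=K .
\end{equation}
In any such theory $\Delta=-\frac12\delta_*$ and $h=-(K^2+c_2)$.
\end{proposition}

\begin{demo}{Proof}
The coproduct for the counit $\int_X$ is $\delta_*$, and $\mu\delta_*(1)=c_2$. With (\ref{e_h}) this gives the last assertion.

Represent $c_2+2K^2$ by a zero-cycle $\sum_xd_x[x]$ with $d_x\in\Z$. For each point $x$ occurring in it, choose a super vector space $V_x$ of superdimension $d_x$ with an even nondegenerate supersymmetric form $(\ ,\ )$. This is possible for any integer $d_x$. Put
\[
 B=H(X)\oplus\bigoplus_xV_x .
\]
Let $a\mapsto a(x)$ be the restriction from $X$ to the point $x$. Extend the product of $H(X)$ by
\[
 av=a(x)v,\qquad vv'=-\tfrac12(v,v')[x]\qquad(v,v'\in V_x),
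\]
and $V_xV_y=0$ for $x\ne y$. This product is commutative. It is associative because $a\cdot[x]=a(x)[x]$, and because $[x]$ restricts to zero at every point, so that all triple products in $\bigoplus_xV_x$ vanish. Extend $\ep=-2\int_X$ by zero on the $V_x$. Then $\ep(vv')=(v,v')$, so $B$ is a Frobenius algebra.

Let $\phi$ be $1$ on $H(X)$ and $-1$ on the $V_x$, and let $\theta=K$. Since $K(x)=0$, we have $\theta B\subset H(X)$, which is the first condition in (\ref{e_tt}). The element $\Delta_B(1)$ is the sum of $-\frac12\delta_*(1)$ and the tensors inverse to the forms on the $V_x$. Therefore
\[
 \mu(\phi\otimes1)\Delta_B(1)=-\tfrac12c_2+\tfrac12\sum_xd_x[x]=K^2,
\]
which is the second condition.
\end{demo}

\begin{remark}\rm
Three crosscaps are homeomorphic to a handle and a crosscap, so $\theta^3=\theta h$ in every theory. For (\ref{e_X}) this reads $K(c_2+2K^2)=0$, which holds on a surface for reasons of dimension. In the equivariant cohomology of the plane with weights $t_1,t_2$ it would read $(t_1+t_2)(t_1+2t_2)(2t_1+t_2)=0$, and it singles out the Jack parameters $1$, $2$ and $\frac12$. Our results therefore do not settle the positivity conjectures of \cite{GJ,Mo}, which concern a general parameter.
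\end{remark}

Now let $Z$ be any unoriented field theory. Let $I=\{1,\dots,2n\}$. By a {\em matching} we mean a partition of $I$ into $n$ pairs, called edges. The group $S_{2n}$ acts transitively on the matchings, with stabilizer $\Z_2\wr S_n$. For matchings $m,m'$ let $C(m,m')$ be the graph with vertex set $I$ and edge set $m\sqcup m'$. It is a closed $1$-manifold. A circle in it with $2k$ vertices is said to have {\em length} $k$. The lengths form a partition of $n$, the {\em type} of $(m,m')$. Types classify the orbits of $S_{2n}$ on pairs of matchings, that is, the double cosets of $\Z_2\wr S_n$ (\cite{M}, Chapter VII.2).

Given matchings $m_1,\dots,m_r$ with $r\ge2$, take a $2r$-gon $P$. Call its sides alternately {\em mirror} and {\em free}, and number the mirror sides $1,\dots,r$ in cyclic order. Let $\Sigma(m_1,\dots,m_r)$ be the quotient of $P\times I$ in which $(x,i)$ is identified with $(x,i')$ whenever $x$ lies on the $j$-th mirror side and $\{i,i'\}\in m_j$. This is a compact surface of Euler characteristic $(2-r)n$. The copies of the free side between the mirror sides $j$ and $j+1$ form $C(m_j,m_{j+1})$, with the vertex $i$ at the midpoint of the $i$-th copy. Here $j$ is taken modulo $r$. These circles make up the boundary.

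The following two facts are immediate from the construction.
\begin{itemize}
\item[(a)] Gluing $\Sigma(m_1,\dots,m_r)$ to $\Sigma(m_1,m_r,m_{r+1},\dots,m_s)$ along $C(m_1,m_r)$ gives $\Sigma(m_1,\dots,m_s)$.
\item[(b)] The surface $\Sigma(m,m')$ is the cylinder over $C(m,m')$. If $r\geq3$ and $m_j=m_{j+1}$, filling the circles of $C(m_j,m_{j+1})$ with discs gives the surface in which the repeated matching occurs once.
\end{itemize}

We define
\[
 \cA_n=\bigoplus_{m,m'}Z\big(C(m,m')\big),
\]
with the product
\[
 (xy)_{m,m''}=\sum_{m'}Z\big(\Sigma(m,m',m'')\big)\big(x_{m,m'}\otimes y_{m',m''}\big).
\]
It is associative by (a). Let $1_{m,m'}\in Z(C(m,m'))$ carry the label $1$ on every circle. By (b), the elements $1_m=1_{m,m}$ are orthogonal idempotents whose sum is the unit. The group $S_{2n}$ acts on all these manifolds by homeomorphisms, and hence on $\cA_n$ by automorphisms. The {\em convolution algebra} of $Z$ is
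\[
 \cH_n=\cA_n^{S_{2n}} .
\]
For the trivial theory $\cA_n$ is a matrix algebra, and $\cH_n$ is the usual Hecke algebra of $(S_{2n},\Z_2\wr S_n)$.

Let $F=\bigoplus_nF_n$ be the symmetric algebra on one copy of $A$ in each weight $k\ge1$. We write $p_k(a)$ for $a\in A$ placed in weight $k$. Define $\Psi:\cA_n\to F_n$ by
\[
 \Psi(b_1\otimes\cdots\otimes b_\ell)=p_{\la_1}(\pi b_1)\cdots p_{\la_\ell}(\pi b_\ell),
\]
where $b_1,\dots,b_\ell$ label circles of lengths $\la_1,\dots,\la_\ell$. The {\em characteristic map} is
\[
 \ch=\frac1{(2n)!}\,\Psi:\ \cH_n\longrightarrow F_n .
\]

\begin{proposition}\label{p_ch}
The map $\Psi$ identifies $F_n$ with the coinvariants of $S_{2n}$ in $\cA_n$. The map $\ch$ is an isomorphism, and $\ch(1)=p_1(1)^n/(2^nn!)$.
\end{proposition}

\begin{demo}{Proof}
The stabilizer of a pair $(m,m')$ with $n_k$ circles of length $k$ is $\prod_kD_k\wr S_{n_k}$, where $D_k$ is dihedral of order $2k$. On the value of a circle the rotations in $D_k$ act trivially and the reflections act by $\phi$. The coinvariants of the stabilizer in $Z(C(m,m'))$ are thus $\bigotimes_k\mathrm{Sym}^{n_k}A$. Summing over types gives the first claim. The second follows because invariants map isomorphically to coinvariants. The third holds because there are $(2n)!/(2^nn!)$ matchings.
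\end{demo}

An element $z\in\cH_n$ therefore acts on $F_n$ by
\begin{equation}\label{e_act}
 z\cdot\Psi(x)=\Psi(zx),\qquad x\in\cA_n .
\end{equation}
In particular $\ch(zy)=z\cdot\ch(y)$ for $y\in\cH_n$.

\section{Cup product and hyperoctahedral convolution}\label{s_main}

We start with an arbitrary unoriented field theory. For $c\in A$ let $T(c)\in\cH_n$ be the sum, over all pairs $(m,m')$ of type $(2,1^{n-2})$, of the element with label $c$ on the circle of length $2$ and label $1$ on the others. Put $T=T(1)$.

\begin{theorem}\label{t_cut}
The element $T(c)$ acts on a monomial in $F$ as the sum of the substitutions
\begin{align*}
 p_k(a)p_l(b)&\longmapsto2kl\,p_{k+l}(cab),\\
 p_k(a)&\longmapsto\frac k2\sum_{i+j=k}p_ip_j\big(\Delta(ca)\big)+\binom k2p_k(\theta ca),
\end{align*}
taken over its unordered pairs of factors and over its factors respectively.
\end{theorem}

\begin{demo}{Proof}
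Write the monomial as $\Psi(x)$, where $x\in Z(C(m',m''))$ has its labels in $A$. The product $T(c)x$ is a sum over the matchings $m$ obtained by choosing two edges of $m'$ and pairing their four ends in one of the two other ways. Fill the $n-1$ circles of $C(m,m')$ in $\Sigma(m,m',m'')$ with discs. The circles of $C(m',m'')$ containing neither edge give cylinders. There is one more component. It has Euler characteristic $-1$ and carries the label $c$.

Suppose the two edges lie on different circles, of lengths $k$ and $l$. There are $kl$ such choices. Both new pairings join the circles, and the component is a pair of pants. The labels are multiplied, and their orientations do not matter since they are $\phi$-invariant. This is the first substitution.

Suppose the two edges lie on one circle of length $k$. One new pairing cuts it into circles of lengths $i$ and $k-i$. The component is a pair of pants, which acts by $\Delta$ once $\pi\otimes\pi$ is applied. For each $i$ there are $k$ ordered pairs of such edges, which gives the first term of the second substitution. The other pairing leaves a single circle of length $k$. The component then has two boundary circles, so it is a projective plane with two holes and acts as multiplication by $\theta$. This happens for all $\binom k2$ pairs of edges.
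\end{demo}

\begin{remark}\rm
Any commutative Frobenius algebra $R$ gives a theory with $B=R\times R$, $\phi$ the exchange of the factors, and $\theta=0$. Here $A=R$ with its counit doubled. Take for $R$ the complex class functions on a finite group $\Gamma$ under convolution, with counit $f\mapsto f(1)/|\Gamma|$. For an irreducible character $\gamma$ of degree $d_\gamma$ we have
\[
 \gamma*\gamma=\frac{|\Gamma|}{d_\gamma}\gamma,\qquad
 \Delta\gamma=\frac{|\Gamma|}{2d_\gamma}\gamma\otimes\gamma .
\]
Let $K_c$ be the characteristic function of a conjugacy class $c$ with centralizer of order $\zeta_c$. Let $\Delta^\gamma$ be the cut-and-join operator of \cite{Go} in the variables $\frac12p_k(\gamma)$. Theorem~\ref{t_cut} gives
\[
 T(K_c)=\sum_\gamma\frac{|\Gamma|^2\gamma(c^{-1})}{d_\gamma^2\zeta_c}\,\Delta^\gamma ,
\]
which is the operator $\Delta_c$ of \cite{FW}.
\end{remark}

Our main result says that the theories of Proposition~\ref{p_tft} give Lehn's operator, and with it the whole cup product.

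\begin{theorem}\label{t_main}
Let $X$ be any smooth projective complex surface, and let $Z$ be an unoriented field theory satisfying {\rm(\ref{e_X})}. Identify $F$ with $\bigoplus_nH(\Xn)$ by
\begin{equation}\label{e_pq}
 p_k(a)=2(-1)^{k-1}q_k(a).
\end{equation}
Then for every $n$ the characteristic map
\[
 \ch:\cH_n\longrightarrow H(\Xn)
\]
is an isomorphism of algebras, both in cohomology and for Chow motives. It takes the convolution with $T$ to Lehn's operator $\fd$.
\end{theorem}

Four lemmas precede the proof. They hold for every unoriented field theory.

For $a\in A$ and $i\in I$, let $a^{(i)}\in\cA_n$ be the sum over $m$ of the element of $Z(C(m,m))$ with label $a$ on the circle through $i$ and label $1$ elsewhere. By (b), multiplication by $a^{(i)}$ on either side multiplies the label of the circle through $i$ by $a$. In particular $a^{(i)}$ is central. For a transposition $\tau=(i\,j)$ put
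\begin{equation}\label{e_s}
 s_\tau=s_{ij}=\sum_{m\not\ni\{i,j\}}1_{m,\tau m}+\sum_{m\ni\{i,j\}}\theta^{(i)}1_m .
\end{equation}
The group $S_{2n}$ acts on the $a^{(i)}$ and the $s_{ij}$ by permuting the indices.

\begin{lemma}\label{l_rel}
We have $a^{(i)}s_{ij}=a^{(j)}s_{ij}$, and $s_\tau s_{\tau'}=s_{\tau\tau'\tau}\,s_\tau$ for all transpositions $\tau,\tau'$.
\end{lemma}

\begin{demo}{Proof}
The first relation holds because $i$ and $j$ lie on the same circle of $C(m,(i\,j)m)$.

For the second we describe products of the $s_\tau$ by branched coverings. Let $D$ be a disc whose boundary is divided into a free side and an oriented mirror side. Given transpositions $\tau_1,\dots,\tau_r$, let $D(\tau_1,\dots,\tau_r)\to D$ be the covering with sheets numbered by $I$ over the free side, and with $r$ simple branch points whose monodromies, along a standard system of paths, are $\tau_1,\dots,\tau_r$. The mirror side has $2n$ lifts, which we number by their initial points. Given a matching $m$, glue these lifts in pairs according to $m$, compatibly with their projections to $D$. The result $D(\tau_1,\dots,\tau_r)/m$ is a surface with boundary $C(m,\tau_r\cdots\tau_1m)$. We claim that
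\begin{equation}\label{e_cover}
 s_{\tau_1}\cdots s_{\tau_r}=\sum_mZ\big(D(\tau_1,\dots,\tau_r)/m\big).
\end{equation}

Let $r=1$ and $\tau_1=(i\,j)$. The sheets $i$ and $j$ form a square with two opposite mirror sides, and the other sheets are copies of $D$. If $\{i,j\}\notin m$, the glued surface is a union of discs. If $\{i,j\}\in m$, the two mirror sides of the square are identified by a half-turn, which gives a M\"obius band, and the other components are discs. This is (\ref{e_s}).

Attaching two copies of $D$ along their free sides to two free sides of a hexagon gives another copy of $D$. Doing this on each sheet shows that the right side of (\ref{e_cover}) is multiplicative under concatenation of sequences. This proves the claim.

Finally, the coverings $D(\tau,\tau')$ and $D(\tau\tau'\tau,\tau)$ differ by a homeomorphism of $D$ which exchanges the two branch points and is the identity on the boundary. The glued surfaces are therefore homeomorphic relative to their boundaries, and (\ref{e_cover}) gives the relation.
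\end{demo}

Thus $s_\tau y=\tau(y)s_\tau$ for every polynomial $y$ in the $s_{ij}$. Define the Jucys--Murphy elements
\[
 \xi_j=\sum_{i<j}s_{ij},\qquad1\le j\le2n .
\]
They commute, since $\xi_j$ is fixed by the transpositions of $\{1,\dots,j-1\}$. For a polynomial $f=\sum_ka_kt^k$ with coefficients in $A$ put
\[
 J(f)=\sum_{j=1}^{2n}\sum_ka_k^{(j)}\xi_j^k .
\]

\begin{lemma}\label{l_inv}
The element $J(f)$ lies in $\cH_n$.
\end{lemma}

\begin{demo}{Proof}
Let $f=at^k$ and $\tau=(j\ j+1)$, and write $s=s_\tau$, $u=\xi_j$, $v=\xi_{j+1}$. Then $\tau$ fixes the other $\xi_i$, while $\tau(u)=v-s$ and $\tau(v)=u+s$. By Lemma~\ref{l_rel} we have $s\,\tau(u)=us$ and $s\,\tau(v)=vs$. Hence, summing over $\alpha+\beta=k-1$,
\begin{align*}
 v^k-\tau(u)^k&=\sum v^\alpha s\,\tau(u)^\beta=\sum v^\alpha u^\beta s,\\
 \tau(v)^k-u^k&=\sum u^\alpha s\,\tau(v)^\beta=\sum u^\alpha v^\beta s .
\end{align*}
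The right sides are equal because $uv=vu$. Therefore
\[
 \tau\big(J(f)\big)-J(f)=\sum u^\alpha v^\beta\big(a^{(j)}-a^{(j+1)}\big)s=0 .
\]
The transpositions $(j\ j+1)$ generate $S_{2n}$.
\end{demo}

Set
\[
 f^\sharp(t)=f(t)+f(t+\theta).
\]
The map $f\mapsto f^\sharp$ is invertible, being twice the identity plus a map which lowers the degree. We define $G_k(a)\in\cH_n$ to be $J(f)$ for the polynomial $f$ with $f^\sharp=at^k$. These elements commute with each other and with all $\xi_j$.

For $k=1$ we have $f=a(\frac12t-\frac14\theta)$. If $(m,m')$ has type $(2,1^{n-2})$, exactly two transpositions take $m$ to $m'$. The terms of $J(f)$ containing $\theta$ cancel, and so (\ref{e_s}) gives
\[
 G_1(a)=T(a).
\]
We let $G_k(a)$ act on $F$ by (\ref{e_act}), for all $n$ at once.

\begin{lemma}\label{l_comm}
As operators on $F$, we have $[G_k(a),p_1(b)]=(\ad T)^k\,p_1(ab)$.
\end{lemma}

\begin{demo}{Proof}
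For $x\in\cA_n$ and $b\in A$, let $b\otimes x\in\cA_{n+1}$ be obtained by adding the edge $\{2n+1,2n+2\}$ to both matchings and labelling the new circle by $b$. Then $\Psi(b\otimes x)=p_1(b)\Psi(x)$. For $j\le2n$ we have $\xi_j(b\otimes x)=b\otimes\xi_jx$, and similarly for $a^{(j)}$. Both $a^{(2n+1)}$ and $a^{(2n+2)}$ take $b\otimes x$ to $ab\otimes x$.

Let $m$ be a matching containing $\{2n+1,2n+2\}$, and let $\{i,i'\}$ be another edge of $m$. The transpositions $(i\ \,2n+2)$ and $(i'\ \,2n+1)$ have the same effect on $m$, so $s_{i,2n+2}1_m=s_{i',2n+1}1_m$. Sum over $i\le2n$ and add the term $s_{2n+1,2n+2}1_m$. With $\eta=\xi_{2n+1}$ we obtain
\[
 \xi_{2n+2}\,1_m=\big(\eta+\theta^{(2n+2)}\big)1_m .
\]
The elements $\xi_{2n+2}$, $\eta$ and $\theta^{(2n+2)}$ commute, so the same identity holds for the powers of $\xi_{2n+2}$ and $\eta+\theta^{(2n+2)}$. The terms $j=2n+1$ and $j=2n+2$ of $J(f)$ therefore act on $b\otimes x$ together as $f^\sharp(\eta)$. This shows that
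\begin{equation}\label{e_step}
 G_k(a)(b\otimes x)-b\otimes G_k(a)x=\eta^k(ab\otimes x).
\end{equation}

Since $\eta$ is fixed by $S_{2n}$, Proposition~\ref{p_ch} allows us to define $E_k(b):F_n\to F_{n+1}$ by
\begin{equation}\label{e_E}
 E_k(b)\Psi(x)=\Psi\big(\eta^k(b\otimes x)\big).
\end{equation}
Then $E_0(b)=p_1(b)$, and (\ref{e_step}) says that $[G_k(a),p_1(b)]=E_k(ab)$. Now take (\ref{e_step}) for $T=G_1(1)$ and multiply it on the left by $\eta^k$, which commutes with $T$. We get $[T,E_k(b)]=E_{k+1}(b)$, and so $E_k(b)=(\ad T)^kp_1(b)$.
\end{demo}

\begin{lemma}\label{l_gen}
The elements $G_k(a)$ generate $\cH_n$. That is, their monomials define a split epimorphism from a finite direct sum of tensor powers of $A$ onto $\cH_n$.
\end{lemma}

\begin{demo}{Proof}
It suffices to prove this for the elements $J(at^k)$. For a partition $\la=(\la_1,\dots,\la_\ell)$ with $|\la|\le n$, define two maps on $A^{\otimes\ell}$ by
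\begin{align*}
 P_\la&=p_{\la_1}(a_1)\cdots p_{\la_\ell}(a_\ell)\,p_1(1)^{n-|\la|},\\
 J_\la&=J(a_1t^{\la_1-1})\cdots J(a_\ell t^{\la_\ell-1}).
\end{align*}
Expand $J_\la$ as a sum of terms $1_my$. Here $y$ is a product of $\ell$ words, the $r$-th of which has the form
\[
 a_r^{(j)}\,s_{i_1j}\cdots s_{i_{\la_r-1}j}
\]
and involves $\la_r$ indices, not necessarily distinct. Let $u\le|\la|$ be the number of edges of $m$ which contain an index of $y$. By (\ref{e_cover}), each of the other edges gives a circle of length $1$ with label $1$. Hence $\Psi(1_my)$ factors through $P_\nu$ for some partition $\nu$ with $|\nu|=u$.

If $u=|\la|$, all the indices lie on different edges of $m$. The $\la_r$ sheets involved in the $r$-th word then form a disc, and attaching their partners under $m$ gives a disc bounded by a circle of length $\la_r$. In this case $\Psi(1_my)=P_\la$. Such terms exist because $|\la|\le n$.

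Thus $\Psi J_\la$ is a positive multiple of $P_\la$, plus terms which factor through the $P_\nu$ with $|\nu|<|\la|$. By induction on $|\la|$, every $P_\la$ factors through $\bigoplus_\nu\Psi J_\nu$. The $P_\la$ with $|\la|=n$ define a split epimorphism onto $F_n$, and we conclude by Proposition~\ref{p_ch}.
\end{demo}

\begin{demo}{Proof of Theorem~\ref{t_main}}
By Proposition~\ref{p_ch} and Theorem~\ref{t_known}(i), $\ch$ is an isomorphism in $\cC$, and $\ch(1)=q_1(1)^n/n!$ is the unit.

Substitute (\ref{e_pq}), $\Delta=-\frac12\delta_*$ and $\theta=K$ into Theorem~\ref{t_cut}. The coefficient of $q_{k+l}(ab)$ in the first substitution becomes
\[
 2kl\cdot\frac{2(-1)^{k+l-1}}{4(-1)^{k+l}}=-kl .
\]
The coefficient of $q_iq_j(\delta_*a)$ in the second becomes
\[
 \frac k2\cdot\Big(-\frac12\Big)\cdot\frac{4(-1)^k}{2(-1)^{k-1}}=\frac k2 ,
\]
and that of $q_k(Ka)$ is $\binom k2$. By Theorem~\ref{t_known}(ii), $T$ acts as $\fd$.

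Consider the operators $R(a)=G_k(a)-\fg_k(a)$. They commute with $\fd$, since $G_k(a)$ commutes with $T$ and $\fg_k(a)$ with $\fd$. They commute with $q_1(b)$ by Lemma~\ref{l_comm} and Theorem~\ref{t_known}(iii). They vanish for $n=0$. Hence $R=0$ by Lemma~\ref{l_unique}, which means that
\begin{equation}\label{e_G}
 \ch\big(G_k(a)y\big)=\fg_k(a)\ch(y),\qquad y\in\cH_n .
\end{equation}
Let $z$ be a monomial in the $G_k(a)$, and let $z'$ be the corresponding monomial in the $\fg_k(a)$. Then $\ch(zy)=z'\ch(y)$. Taking $y=1$ gives $z'=\ch(z)$, so $\ch(zy)=\ch(z)\ch(y)$. By Lemma~\ref{l_gen} this holds for all $z\in\cH_n$.
\end{demo}

From (\ref{e_grr}), (\ref{e_E}) and (\ref{e_G}) we read off the group theoretic meaning of the tautological classes and of Lehn's higher derivatives.

\begin{corollary}\label{c_jm}
We have $\ch(G_k(a))=\fg_k(a)$. In particular
\[
 \ch\Big(\frac1{k!}\sum_{j=1}^{2n}\xi_j^k\Big)=\Ch_k\big((\cO_X\oplus\omega_X)^{[n]}\big).
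\]
The operator $(\ad\fd)^kq_1(b)$ takes $\Psi(x)$ to $\frac12\Psi\big(\xi_{2n+1}^k(b\otimes x)\big)$ for $x\in\cA_n$.
\end{corollary}

\begin{remark}\rm
For a del Pezzo surface $X$ there is a geometric choice of $Z$. Let $Y\to X$ be the K3 double cover branched along a smooth curve in $|-2K|$, with ramification curve $C$. Take $B=H^*(Y)$, $\ep=-\int_Y$, $\phi$ the covering involution, and $\theta=-[C]$. The second condition in (\ref{e_tt}) follows from the Lefschetz formula and the equality $C^2=-\chi(C)$. Taking preimages of subschemes gives a map $\Xn\to Y^{[2n]}$, under which $\cO_Y^{[2n]}$ pulls back to $(\cO_X\oplus\omega_X)^{[n]}$. This accounts for the group $S_{2n}$ and for the bundle in Corollary~\ref{c_jm}. Proposition~\ref{p_tft} supplies a substitute for $H^*(Y)$ when no such cover exists.
\end{remark}

Finally we write out the product without reference to $B$. Let $\la^1,\dots,\la^r$ be partitions of $n$, with $r\ge2$. A {\em gluing} of type $(\la^1,\dots,\la^r)$ is a sequence of matchings $m_1,\dots,m_r$, together with a numbering of the circles of each $C(m_j,m_{j+1})$ such that the $i$-th circle has length $\la^j_i$. Here $m_{r+1}=m_1$. The boundary circles of $\Sigma(m_1,\dots,m_r)$ are then indexed by the pairs $(j,i)$.

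For a connected component $\Sigma$ of this surface, let $\widehat\Sigma$ be the closed surface obtained by filling its boundary with discs. It is orientable exactly when the corresponding component of the graph $m_1\cup\dots\cup m_r$ is bipartite. Since $X$ has dimension two, (\ref{e_w}) and Proposition~\ref{p_tft} give the following weights.
\[
\begin{array}{c|ccccc}
 \widehat\Sigma&\text{sphere}&\mathbb{RP}^2&\text{torus}&\text{Klein bottle}&\text{any other}\\ \hline
 w(\Sigma)&1&K&-(K^2+c_2)&K^2&0
\end{array}
\]

\begin{theorem}\label{t_count}
Let $u_j=\prod_iq_{\la^j_i}(a_{ji})\in H(\Xn)$ for $j=1,\dots,r$. Then
\[
 \int_{\Xn}u_1\cdots u_r
 =\kappa\sum_{\rm gluings}\ \prod_{\Sigma}
 \Big(-2\int_Xw(\Sigma)\prod_{(j,i)\subset\partial\Sigma}a_{ji}\Big),
\]
where $\Sigma$ runs over the connected components of $\Sigma(m_1,\dots,m_r)$, and
\[
 \kappa=\frac{(-1)^n}{(2n)!}\prod_{j,i}(-1)^{\la^j_i-1}\la^j_i .
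\]
For motives this is an equality of cycle classes on $X^L$, where $L$ is the total number of parts.
\end{theorem}

\begin{demo}{Proof}
The group $S_{2n}$ acts transitively on the pairs $(m,m')$ with numbered circles of lengths $\la^j_1,\la^j_2,\dots$, and the stabilizer has order $\prod_i2\la^j_i$. Let $z_j\in\cH_n$ be the sum, over these numbered pairs, of the element with label $a_{ji}$ on the $i$-th circle. By (\ref{e_pq}),
\[
 \ch(z_j)=\prod_i\frac{p_{\la^j_i}(a_{ji})}{2\la^j_i}
 =u_j\prod_i\frac{(-1)^{\la^j_i-1}}{\la^j_i}.
\]
By Theorem~\ref{t_known}(i), the integral of $p_1(a_1)\cdots p_1(a_n)$ is $(-1)^n\prod_i\ep(a_i)$, and the other monomials have integral zero. Hence for $z\in\cH_n$,
\[
 \int_{\Xn}\ch(z)=\frac{(-1)^n}{(2n)!}\sum_m\ep^{\otimes n}(z_{m,m}).
\]
Apply this to $z=z_1\cdots z_r$ and use Theorem~\ref{t_main}. By (a) and (b), the sum on the right is the sum over all gluings of the value of $Z$ on $\Sigma(m_1,\dots,m_r)$ with the inputs $a_{ji}$. These inputs are $\phi$-invariant, so each component $\Sigma$ contributes $\ep\big(w(\Sigma)\prod a_{ji}\big)$.
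\end{demo}

By Poincar\'e duality, the case $r=3$ gives all structure constants of the ring. We end with two examples.

For $n=2$ there are three matchings, and any two distinct ones form a pair of type $(2)$. For $r=3$ there are six gluings, all projective planes. For $r=4$ there are six tori and twelve Klein bottles. Thus
\[
 \int_{X^{[2]}}q_2(a)\cup q_2(1)^{\cup2}=4\int_XKa,\qquad
 \int_{X^{[2]}}q_2(1)^{\cup4}=8\int_X(c_2-K^2).
\]
Both values agree with the direct computation on the boundary divisor $\mathbb P(T_X)$, whose normal bundle is $\cO(-2)$.

For $n=3$, each of the $120$ pairs of type $(3)$ extends to four gluings of type $((3),(3),(3))$, namely one torus and three Klein bottles. The locus of subschemes supported at a single point therefore has triple self-intersection
\[
 \int_{X^{[3]}}q_3(1)^{\cup3}=9\int_X(2K^2-c_2).
\]

\end{document}
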